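\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,parskip}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\Div}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\R}{\mathcal R}
\newcommand{\V}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Aut}{Aut}
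\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Vector fields and automorphism groups of spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the module of global vector fields on an arbitrary complex spherical variety from its combinatorial invariants. This extends Demazure's theory of roots from toric varieties to all complete spherical varieties: we decompose the Lie algebra of the automorphism group, and determine the unipotent radical and the orbits of the connected automorphism group. We also determine the weights of the $B$-root subgroups of every affine spherical variety. Our main tool is a procedure that glues vector fields constructed separately along the $B$-stable divisors.
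\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over $\CC$ with Borel subgroup $B$, and let $X$ be a {\em spherical} $G$-variety, that is, a normal $G$-variety with an open $B$-orbit. If $X$ is complete then $\Aut^\circ(X)$ is a linear algebraic group, often much larger than $G$ and often not reductive. When $G$ is a torus, Demazure \cite{De70} described it by means of a finite set of {\em roots} read off from the fan (see \cite{Co95} for singular varieties). Spherical varieties also have a combinatorial classification, and it is a long-standing problem to read their automorphisms from it. The lack of such a description is pointed out in \cite{Av15}, and the lack of a criterion for reductivity in \cite{BHK26}.

The present paper solves this problem, with no assumption on the singularities, the colors or the open orbit of $X$. We define a set $\R$ of {\em Demazure roots} of $X$, and attach a dominant weight $\overline\lambda$ to each $\lambda\in\R$ (Definition~\ref{def:root}). For complete $X$ we prove that, as a $G$-module,
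\[
\Lie\Aut^\circ(X)\;\cong\;\Lie\Aut^\circ(G/P_-)\;\oplus\;\Sigma^\perp\;\oplus\;\bigoplus_{\lambda\in\R}V(\overline\lambda)
\]
(Theorem~\ref{thm:complete}). Here $P_-$ is opposite to the stabilizer of the open $B$-orbit, $\Sigma$ is the set of spherical roots, and its annihilator $\Sigma^\perp$ is a trivial module. The unipotent radical corresponds to those $\lambda$ that have no opposite in $\R$ modulo $\QQ\Sigma$ (Theorem~\ref{thm:levi}). In particular, every complete embedding of $G/H$ has semisimple connected automorphism group if $N_G(H)/H$ is finite. The set $\R$ also determines the orbits of $\Aut^\circ(X)$, and decides whether $X$ is homogeneous or log homogeneous (Theorem~\ref{thm:orbits} and Corollary~\ref{cor:log}).

These results come from a formula valid for all spherical varieties, complete or not: Theorem~\ref{thm:main} gives the multiplicity of each simple $G$-module in the space of vector fields on $X$. For affine $X$ it yields the weights of all one-parameter unipotent groups of automorphisms normalized by $B$ (Corollary~\ref{cor:affine}). The study of these {\em $B$-root subgroups} was begun by Arzhantsev and Avdeev \cite{AA22}. Our vector fields are obtained by a finite recursion, and we do not give closed formulae for their brackets.

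Several special cases were known. Flag varieties are treated in \cite{De77}. Bien and Brion \cite{BB96} studied vector fields on smooth complete toroidal varieties by means of a vanishing theorem. Brion \cite{Br07a} proved semisimplicity for wonderful varieties, whose automorphism groups were then determined by Pezzini \cite{Pe09}; see also \cite{Pe15}. Among horospherical varieties, the answer is known for the smooth projective ones of Picard number one (Pasquier \cite{Pa09}), for the complete ones in semisimple rank one (Avdeev and Zhgoon \cite{AZ23}), and for the smooth complete toroidal ones (Barban, Hwang and Kwon \cite{BHK26}). Chernov and Rolgin \cite{CR26} described the orbits of $\Aut^\circ(X)$ when $X$ is toroidal and either affine or smooth and complete.

Our starting point is Pezzini's work \cite{Pe17,Pe26}, which attaches a cone of valuations and an embedding theory to a given group acting on $X$ with Levi subgroup $G$. We compute this cone for the full connected automorphism group. The description of semiinvariant vector fields on the open $B$-orbit in Section~\ref{s:leading} is as in \cite{AZ22,AZ23}. The shape of Definition~\ref{def:root} was suggested by the degrees of monopole operators on Coulomb branches \cite{BFN18}, which play no role in the proofs.

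The first part of the paper, Sections~\ref{s:roots}--\ref{s:gluing}, proves the multiplicity formula. The difficulty is to construct vector fields that are regular along all the colors at once. We construct them for one simple root at a time, and correct these partial solutions term by term until they agree. The second part, Sections~\ref{s:aut} and~\ref{s:orbits}, deals with automorphism groups, and Section~\ref{s:examples} contains examples.

\section{Notation and basic facts}

Let $T\subseteq B$ be a maximal torus and $U$ the unipotent radical of $B$. Let $\Phi\supseteq S$ be the roots and the simple roots, and $e_\beta\in\fg$ root vectors. For a weight $\lambda$ and $\alpha\in S$ we put $\lambda_\alpha=\pair{\alpha^\vee}{\lambda}$, and $V(\lambda)$ denotes the simple module of highest weight $\lambda$. We fix a rational scalar product $(\,,)$ on weights, invariant under the Weyl group. We also fix a total order on the root lattice, compatible with addition, for which $S$ is positive.

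Throughout, $X$ is a spherical $G$-variety and $\Vect(X)$ is the rational $G$-module of derivations of $\mathcal O_X$. Elements of $\fg$ are regarded as vector fields. By normality, a rational vector field is regular if it is regular along all prime divisors.

Let $\Xi$ be the lattice of weights of $B$-eigenvectors in $\CC(X)$, and choose eigenvectors $f_\chi$, $\chi\in\Xi$, with $f_\chi f_\nu=f_{\chi+\nu}$. Put $N=\Hom(\Xi,\QQ)$ and $N_\CC=N\otimes\CC$. Let $\Div$ be the set of $B$-stable prime divisors. For $E\in\Div$, the order of $f_\chi$ along $E$ is $\pair{\rho(E)}{\chi}$. The $G$-invariant valuations form the cone
\[
\V=\{v\in N\mid \pair{v}{\sigma}\le0\text{ for all }\sigma\in\Sigma\},
\]
where $\Sigma\subseteq\Xi$ is the set of spherical roots. We write $\Sigma^\perp$ for the annihilator of $\Sigma$ in $N_\CC$.

For $\alpha\in S$ let $\Div(\alpha)$ be the set of colors {\em moved} by $\alpha$, i.e.\ of those $E\in\Div$ to which $e_{-\alpha}$ is not tangent. Put $S^p=\{\alpha\in S\mid\Div(\alpha)=\varnothing\}$. The stabilizer $P=L\ltimes P^u$ of the open $B$-orbit is the parabolic subgroup associated with $S^p$, and $\Phi^u$ denotes the set of roots of $P^u$.

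We use the following facts, for which \cite{Ti11} is a general reference.

\begin{itemize}
\item[(F1)] \cite{Lu97,Lu01} If $\alpha\in S^p$ then $\alpha^\vee|_\Xi=0$. Any other $\alpha\in S$ has one of three types.
\begin{itemize}
\item[$(a)$] $\alpha\in\Sigma$, $\Div(\alpha)=\{E,E'\}$ and $\rho(E)+\rho(E')=\alpha^\vee|_\Xi$.
\item[$(2a)$] $2\alpha\in\Sigma$, $\Div(\alpha)=\{E\}$ and $2\rho(E)=\alpha^\vee|_\Xi$.
\item[$(b)$] $\alpha,2\alpha\notin\Sigma$, $\Div(\alpha)=\{E\}$ and $\rho(E)=\alpha^\vee|_\Xi$.
\end{itemize}
Call two orthogonal simple roots {\em partners} if their sum is proportional to a spherical root. Partners have type $(b)$ and move the same color. If two distinct simple roots $\alpha,\alpha'$ move a common color and are not partners, then both have type $(a)$ and $\Div(\alpha)\ne\Div(\alpha')$.
\item[(F2)] \cite{Lu01} Let $E\in\Div$ be $G$-stable or moved by a root of type $(a)$, and let $\sigma\in\Sigma$. Then $\pair{\rho(E)}{\sigma}>0$ if and only if $\sigma$ is a simple root moving $E$.
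\item[(F3)] \cite{Br90,Kn91} The spherical roots lie in $\QQ_{\ge0}S$, are linearly independent, and have pairwise non-positive scalar products. If $X$ is affine, the cone $\QQ_{\ge0}\Sigma$ is generated by the weights $\lambda+\nu-\kappa$ such that $V(\kappa)\subseteq V(\lambda)V(\nu)$ in $\CC[X]$.
\item[(F4)] (Local structure, \cite{Kn94}.) The open $B$-orbit is $P$-isomorphic to $P^u\times Z_0$, where the {\em slice} $Z_0$ is a $T$-orbit fixed pointwise by $(L,L)$. If $X$ is affine and $f\in\CC[X]$ is a $B$-eigenvector of weight $\omega$, let $Q=M\ltimes Q^u$ be the parabolic subgroup associated with $\{\alpha\in S\mid\omega_\alpha=0\}$. Then $X_f\cong Q^u\times Z$ for a closed $M$-stable subvariety $Z\subseteq X_f$.
\end{itemize}

For $\alpha\in S\smallsetminus S^p$, let $C_\alpha$ be the connected component of $\alpha$ in the Dynkin diagram of $S^p\cup\{\alpha\}$. Since $\Sigma$ is orthogonal to $S^p$, if $C_\alpha\ne\{\alpha\}$ then $\alpha$ has type $(b)$ and no partner.

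\section{Demazure roots}\label{s:roots}

\begin{definition}
A divisor $E\in\Div$ is {\em toric} if it is $G$-stable or moved by a simple root of type $(a)$. In this case we put $\theta_E=0$.

A divisor $E$ is {\em linear} if it is moved by a simple root $\alpha$ of type $(b)$ with no partner, and either $C_\alpha$ has type $\mathsf A_n$ ($n\ge1$) and $\alpha$ is an end, or $C_\alpha$ has type $\mathsf C_n$ ($n\ge2$) and $\alpha$ is the short end. In this case $\theta_E$ is the highest root of $C_\alpha$.
\end{definition}

\begin{definition}\label{def:root}
An element $\lambda\in\Xi$ is a {\em Demazure root} if there is a toric or linear divisor $E$, called the {\em divisor of $\lambda$}, such that:
\begin{enumerate}
\item $\pair{\rho(E)}{\lambda}=-1$, and $\pair{\rho(F)}{\lambda}\ge0$ for all $F\in\Div\smallsetminus\{E\}$;
\item the weight $\overline\lambda=\lambda+\theta_E$ is dominant;
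\item\label{def:root:3} if $E$ is toric, then $\pair{\rho(E)}{\sigma}\ge0$ for all $\sigma\in\Sigma$ orthogonal to $\lambda$.
\end{enumerate}
The set of Demazure roots is denoted by $\R$.
\end{definition}

Notice that a dominant weight $\mu$ is orthogonal to $\sigma\in\Sigma$ if and only if $\mu_\alpha=0$ for all $\alpha\in\supp\sigma$.

\begin{definition}
For a weight $\mu$ put
\[
\Psi(\mu)=\{\beta\in\Phi^u\mid \mu-\beta\in\Xi,\text{ and }\beta+\gamma\notin\Phi\text{ for all }\gamma\in S^p\}.
\]
A toric divisor $E$ {\em blocks} $\beta\in\Psi(\mu)$ if $\pair{\rho(E)}{\mu-\beta}<0$. A simple root $\alpha\notin S^p$ with $\mu_\alpha\ge0$ {\em blocks} $\beta$ if
\[
\beta-(\mu_\alpha+1)\alpha\in\Phi^u\cup\{0\}.
\]
For $\mu$ dominant, let $\Psi^+(\mu)$ be the set of elements of $\Psi(\mu)$ that are not blocked, and put
\[
N(\mu)=\begin{cases}
\{a\in N_\CC\mid\pair{a}{\sigma}=0\ \ \forall\sigma\in\Sigma\cap\mu^\perp\}&\text{if $\mu\in\Xi$ and $f_\mu\in\CC[X]$,}\\
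\CC\rho(E)&\text{if $\mu\in\R$ has toric divisor $E$,}\\
0&\text{otherwise.}
\end{cases}
\]
\end{definition}

\begin{theorem}\label{thm:main}
For every spherical variety $X$ and every dominant weight $\mu$, the multiplicity of $V(\mu)$ in $\Vect(X)$ is $\dim N(\mu)+|\Psi^+(\mu)|$.
\end{theorem}

The proof is completed in Section~\ref{s:gluing}. It requires two lemmas on root systems.

\begin{lemma}\label{lemma:support}
If $\beta\in\Psi^+(\mu)$, then $\mu_\gamma>0$ for some $\gamma\in\supp\beta$.
\end{lemma}
\begin{proof}
Suppose not. For $\gamma\in S^p\cap\supp\beta$ we have $\beta_\gamma=\mu_\gamma=0$ and $[e_\gamma,e_\beta]=0$, so also $[e_{-\gamma},e_\beta]=0$. Choose $\alpha\in\supp\beta$ with $\beta_\alpha>0$; then $\alpha\notin S^p$. Since $\alpha$ does not block $\beta$, the difference $\delta=\beta-\alpha$ is a root supported in $S^p\cap\supp\beta$. Hence $[e_{-\delta},e_\beta]=0$, which is absurd because $\beta-\delta$ is a root.
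\end{proof}

\begin{lemma}\label{lemma:two}
Let $\beta\in\Psi(\mu)$, let $\alpha\ne\alpha'$ be in $S\smallsetminus S^p$, and suppose that $\beta-m\alpha$ and $\beta-m'\alpha'$ are positive roots, with $m,m'\ge1$.
\begin{enumerate}
\item If $\supp\beta\not\subseteq S^p\cup\{\alpha,\alpha'\}$ then, up to exchanging $(\alpha,m)$ and $(\alpha',m')$,
\[
\beta-m\alpha-\big(m'-m\pair{\alpha'^\vee}{\alpha}\big)\alpha'\in\Phi^u.
\]
\item Otherwise $m=m'=1$, and $\beta_\gamma=0$ for all $\gamma\in S^p\cap\supp\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) It is enough to show that this weight is a root, since it has a positive coefficient at a third simple root outside $S^p$. If $\alpha$ and $\alpha'$ are orthogonal, this holds because the two copies of $\mathfrak{sl}_2$ commute.

Otherwise the roots in the span of $\alpha,\alpha',\beta$ form a system of type $\mathsf A_3$, $\mathsf B_3$ or $\mathsf C_3$, in which $\alpha,\alpha'$ are simple. The roots in $\beta+\ZZ\alpha+\ZZ\alpha'$ are then the weights of a trivial module, a standard module of $\mathfrak{sl}_3$, $\mathfrak{sp}_4$ or $\mathfrak{so}_5$, the $\mathfrak{sl}_3$-module $S^2\CC^3$, or the dual of one of these. Except for $S^2\CC^3$ and its dual, the weights form a chain for the dominance order, so they cannot include both $\beta-\alpha$ and $\beta-\alpha'$. In the remaining case we may write $\alpha=\epsilon_1-\epsilon_2$ and $\alpha'=\epsilon_2-\epsilon_3$, the weights being $\epsilon_i+\epsilon_j$. Then $\beta=\epsilon_1+\epsilon_2$, $m=m'=1$, and $\beta-\alpha-2\alpha'=2\epsilon_3$ is a root.

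(2) Call $\gamma\in S$ a descent if $\beta-\gamma$ is a root. In type $\mathsf G_2$ the only root with two descents is $\alpha+\alpha'$. In the other types root strings have at most three elements, so $\beta_\gamma\ge0$ for each descent $\gamma$. The same inequality holds for $\gamma\in S^p$. Thus $\beta$ is the highest root or the highest short root of its support. Those with more than one descent are, in Bourbaki's numbering:
\[
\begin{array}{c|c|c}
\supp\beta&\beta&\text{descents}\\\hline
\mathsf A_n,\ \mathsf B_n\ (n\ge2)&\alpha_1+\dots+\alpha_n&\alpha_1,\alpha_n\\
\mathsf C_n\ (n\ge3)&\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n&\alpha_1,\alpha_2\\
\mathsf F_4&\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4&\alpha_3,\alpha_4
\end{array}
\]
In each case there are exactly two descents, and $m=m'=1$. For $\gamma\in S^p$ neither $\beta+\gamma$ nor $\beta-\gamma$ is a root, so $\beta_\gamma=0$.
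\end{proof}

\section{Leading terms of vector fields}\label{s:leading}

Let $\E_\mu$ be the space of rational vector fields on $X$ that are $B$-semiinvariant of weight $\mu$. For $\xi\in\E_\mu$ there is a unique $a\in N_\CC$ such that
\[
\xi(f_\nu)=\pair{a}{\nu}f_{\mu+\nu}\qquad(\nu\in\Xi),
\]
with $a=0$ if $\mu\notin\Xi$. We call $a$ the {\em horizontal part} of $\xi$, and we say that $\xi$ is {\em vertical} if $a=0$.

Choose a slice $Z_0$. For $a\in N_\CC$ let $\partial_a$ be the vector field on the second factor of $P^u\times Z_0$ with $\partial_af_\nu=\pair a\nu f_\nu$. For $\beta\in\Phi^u$ let $\varepsilon_\beta$ be the $P^u$-invariant field that equals $e_\beta$ along $Z_0$. The $\partial_a$ are $P$-invariant, and $e_\beta\mapsto\varepsilon_\beta$ is $L$-equivariant. Hence $\E_\mu$ consists of the fields
\begin{equation}\label{eq:form}
\xi=f_\mu\partial_a+\sum_{\beta\in\Psi(\mu)}c_\beta f_{\mu-\beta}\,\varepsilon_\beta\qquad(c_\beta\in\CC),
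\end{equation}
where the first term is absent if $\mu\notin\Xi$.

\begin{definition}
The {\em leading root} of a non-zero $\xi\in\E_\mu$ is $0$ if $a\ne0$, and is the least $\beta$ with $c_\beta\ne0$ otherwise. The {\em degree} of $\xi$ is $\mu$ minus its leading root.
\end{definition}

These notions do not depend on the slice. Indeed $\varepsilon_\beta$ equals $\Ad(u)e_\beta$ at the point $(u,z)$. So a vertical field with leading root $\beta$ has the form
\begin{equation}\label{eq:lead}
\xi=c_\beta f_{\mu-\beta}\,e_\beta+\sum_{\beta'\in\Phi^u,\ \beta'>\beta}g_{\beta'}e_{\beta'},\qquad g_{\beta'}\in\CC(X),
\end{equation}
and the $e_{\beta'}$ with $\beta'\in\Phi^u$ are linearly independent over $\CC(X)$. If $\delta$ is a positive root of $L$, then $\Ad(u)e_\delta$ vanishes at $(u,z)$, so $e_\delta$ is a combination of the $e_{\beta'}$ with $\beta'\in\Phi^u$ and $\beta'>\delta$. To recognize the leading root we may therefore allow all roots $\beta'>\beta$ in (\ref{eq:lead}).

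We will prove Theorem~\ref{thm:main} in the following more precise form.

\begin{theorem}\label{thm:precise}
Let $\mu$ be dominant. The set of horizontal parts of the regular fields in $\E_\mu$ is $N(\mu)$. The set of leading roots of the non-zero regular vertical fields in $\E_\mu$ is $\Psi^+(\mu)$.
\end{theorem}

We first pass to a variant of the Cox ring. The next lemma is an infinitesimal analogue of \cite[Lemma~5.4]{Pe17}.

\begin{lemma}\label{lemma:tangent}
Let $\xi\in\E_\mu$ be regular and not tangent to $E\in\Div$. Then $\xi$ is not vertical, $\pair{\rho(E)}\mu=-1$, and $f_\mu$ has no other pole.
\end{lemma}
\begin{proof}
If $\rho(E)=0$, then all the $f_\nu$ restrict to non-zero functions on $E$. The general $U$-orbits in $E$ are then smaller than those in $X$. The local flow of $\xi$ preserves the dimension of $U$-orbits, so $\xi$ is tangent to $E$, a contradiction.

Choose $\nu$ with $\pair{\rho(E)}\nu\ne0$. Then $\xi$ lowers the order of $f_\nu$ along $E$ by exactly one. So the horizontal part $a$ is non-zero, and $\pair{\rho(E)}\mu=-1$.

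Let $F$ be any pole of $f_\mu$. Since $\mu$ is dominant, $F$ is toric by (F1). Since $\xi$ is regular along $F$, the functional $a$ vanishes on $\ker\rho(F)$. Hence $\rho(F)$ is a positive multiple of $\rho(E)$. If $E$ and $F$ are $G$-stable this gives $E=F$. Otherwise they are moved by the same simple root $\alpha$ by (F2), and $E\ne F$ would give $\mu_\alpha<0$.
\end{proof}

\begin{lemma}\label{lemma:cox}
After replacing $G$ with a finite cover, there is a factorial affine spherical $(G\times\Gm^\Div)$-variety $Y$ with $\CC(X)=\CC(Y)^{\Gm^\Div}$, such that:
\begin{enumerate}
\item $Y$ has the same spherical roots as $X$, and its $B$-stable prime divisors correspond to those of $X$, compatibly with $\rho$ and with the sets $\Div(\alpha)$;
\item for a weight $\mu$ of $T$, restriction to $\CC(X)$ maps the regular fields in $\E_\mu(Y)$ onto those in $\E_\mu(X)$. On vertical fields it is a bijection preserving leading roots.
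\end{enumerate}
Here the Borel subgroup acting on $Y$ is $B\times\Gm^\Div$, again denoted by $B$.
\end{lemma}
\begin{proof}
We may replace $X$ with its smooth locus, and linearize the line bundles $\mathcal O(E)$, $E\in\Div$. Let $\widehat X\to X$ be the associated $\Gm^\Div$-torsor. It is spherical, and the inverse image of $E$ has an equation $s_E$. Since $\Div$ generates the class group, $\widehat X$ is quasi-affine with trivial class group. The algebra $\CC[\widehat X]$ is finitely generated, because its algebra of $U$-invariants is. Let $Y$ be its spectrum; the complement of $\widehat X$ in $Y$ has codimension at least two. The valuation cone of $Y$ is the inverse image of $\V$, and (1) follows.

A regular field of weight $\mu$ on $Y$ is $\Gm^\Div$-invariant, so it descends to $X$. Conversely, extend a regular $\xi\in\E_\mu(X)$ to $\CC(Y)$ by $\xi(s_E)=g_Es_E$, with $g_E\in\CC(X)$. The extension is regular if $g_E-\xi(t)/t$ is regular whenever $t$ is a local equation of $E$. If $\xi$ is tangent to $E$ we take $g_E=0$. If not, by Lemma~\ref{lemma:tangent} we can take $g_E=\xi(f_{-\mu})/f_{-\mu}\in\CC f_\mu$. For vertical $\xi$ all the $g_E$ vanish, so the extension is vertical and has the same expression (\ref{eq:lead}).
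\end{proof}

\section{Necessary conditions}\label{s:necessary}

In this section and the next, $X$ is affine and factorial, and $s_E$ is an equation of $E\in\Div$. Thus $\CC[X]^U$ is a polynomial ring in the $s_E$ over a ring of Laurent polynomials. For a toric divisor $E$, let $\E^E_\mu\subseteq\E_\mu$ consist of the fields regular along $E$. For $\alpha\in S\smallsetminus S^p$, let $\E^\alpha_\mu$ consist of those regular along all elements of $\Div(\alpha)$.

\begin{lemma}\label{lemma:toric}
Let $E,E'$ be toric divisors, possibly equal, with $\{E,E'\}\ne\Div(\alpha)$ for all $\alpha$.
\begin{enumerate}
\item A root blocked by both $E$ and $E'$ is not the leading root of an element of $\E^E_\mu+\E^{E'}_\mu$.
\item Each $\beta\in\Psi(\mu)$ not blocked by $E$ is the leading root of an element of $\E^E_\mu$.
\item If $\mu\in\R$ has toric divisor $E_0$, then some element of $\E_\mu^E$ has horizontal part $\rho(E_0)$.
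\end{enumerate}
\end{lemma}
\begin{proof}
Apply (F4) to the product $f$ of the $s_F$ with $F\ne E,E'$. Each simple root outside $S^p$ moves such an $F$, so $X_f\cong P^u\times Z$. Since $\Xi$ is orthogonal to $S^p$, the group $(L,L)$ acts trivially on $Z$, and $\CC[Z]=\CC[X_f]^U$. Take the open orbit of $Z$ as slice. Then (\ref{eq:form}) is regular along $E$, or along $E'$, if and only if each summand is. This gives (1) and (2). For (3) take $f_\mu\partial_{\rho(E_0)}=f_\mu s_{E_0}\,\partial/\partial s_{E_0}$.
\end{proof}

\begin{lemma}\label{lemma:Delta}
Let $\alpha\in S\smallsetminus S^p$ and suppose $m=\mu_\alpha+1\ge1$. The operator $\Delta_\alpha=(\ad e_{-\alpha})^m$ maps $\E_\mu$ to $\E_{\mu-m\alpha}$, preserves regularity along every prime divisor, and has kernel $\E^\alpha_\mu$.

Suppose that $\alpha$ blocks the leading root $\beta$ of a vertical field $\xi\in\E_\mu$. Then $\Delta_\alpha\xi$ is non-zero with leading root $\beta-m\alpha$. If $\beta=m\alpha$, its horizontal part is proportional to $\alpha^\vee|_\Xi$.
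\end{lemma}
\begin{proof}
Semiinvariance of $\Delta_\alpha\xi$ is the usual computation in a Verma module. Regularity is preserved because $e_{-\alpha}$ is regular. An element of $\E_\mu^\alpha$ is regular on an open set stable under the minimal parabolic subgroup of $\alpha$. So it generates a finite-dimensional $\mathfrak{sl}_2$-module, and it is killed by $\Delta_\alpha$. Conversely, $e_{-\alpha}$ is generically transversal to each element of $\Div(\alpha)$, so $\ad e_{-\alpha}$ raises the order of a pole there by exactly one. This determines the kernel.

By (\ref{eq:lead}) and the Leibniz rule, $\Delta_\alpha\xi$ is $c_\beta f_{\mu-\beta}(\ad e_{-\alpha})^me_\beta$ plus a $\CC(X)$-combination of root vectors of weights $>\beta-m\alpha$. Here $(\ad e_{-\alpha})^me_\beta$ is a non-zero multiple of $e_{\beta-m\alpha}$, or of $\alpha^\vee$ if $\beta=m\alpha$. Finally, $\alpha^\vee$ is positive on the weight of $s_F$ for $F\in\Div(\alpha)$.
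\end{proof}

\begin{proposition}\label{prop:necessary}
Let $\xi\in\E_\mu$ be regular and non-zero. Its horizontal part $a$ is in $N(\mu)$. If $a=0$, its leading root is in $\Psi^+(\mu)$.
\end{proposition}
\begin{proof}
The second assertion follows from the two lemmas. Let $a\ne0$. Since $\xi$ preserves $\CC[X]^U$, either $f_\mu$ is regular, or it has a single pole $E$, which is simple, and $a\in\CC\rho(E)$. In the latter case $E$ is toric because $\mu$ is dominant, and we may assume $a=\rho(E)$.

Let $\sigma\in\Sigma$ be orthogonal to $\mu$. Let $M$ be the Levi subgroup with simple roots $\{\alpha\mid\mu_\alpha=0\}$, so that $\xi$ commutes with $(M,M)$. Write $V_M(\lambda)$ for the $M$-module generated by $f_\lambda$. By (F3) there are $\lambda,\nu$ and $k>0$ such that $f_\kappa\in V(\lambda)V(\nu)$, where $\kappa=\lambda+\nu-k\sigma$. Since $\sigma$ is supported on the simple roots of $M$, comparing weights gives $f_\kappa\in V_M(\lambda)V_M(\nu)$.

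If $f_\mu$ is regular then it is $(M,M)$-invariant, so $\xi$ acts on $V_M(\lambda)$ as multiplication by $\pair a\lambda f_\mu$. The Leibniz rule gives $\pair a\kappa=\pair a{\lambda+\nu}$, i.e.\ $\pair a\sigma=0$.

In the other case, $\xi^j$ kills $V_M(\lambda)$ if and only if $j>\pair a\lambda$. The Leibniz rule gives $\pair a\kappa\le\pair a{\lambda+\nu}$, i.e.\ $\pair{\rho(E)}\sigma\ge0$. Thus $\mu\in\R$.
\end{proof}

\section{Localization at a simple root}\label{s:local}

Most of our vector fields come from the following construction.

\begin{lemma}\label{lemma:PRV}
Let $f_\chi$ be regular, and let $x=e_\beta$ with $\beta\in\Phi^u$, or $x\in\Lie T$ and $\beta=0$. Suppose that $(\ad e_\gamma)^{\chi_\gamma+1}x=0$ for all $\gamma\in S$. Then $\E_{\chi+\beta}$ contains a regular field $f_\chi x+\sum_{\beta'>\beta}g_{\beta'}e_{\beta'}$.
\end{lemma}
\begin{proof}
By \cite[Theorem~2.1]{PRV67}, the hypothesis on $x$ is the condition for $V(\chi)\otimes\fg$ to contain a highest weight vector of the form $f_\chi\otimes x+\sum_{\beta'>\beta}g_{\beta'}\otimes e_{\beta'}$. Take its image in $\Vect(X)$.
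\end{proof}

Fix $\alpha\in S\smallsetminus S^p$, and let $J$ consist of $\alpha$ and its partners. Let $f$ be the product of the $s_F$ with $F\notin\Div(\alpha)$, and $\omega$ its weight. By (F1), $\omega_\gamma=0$ if and only if $\gamma\in S^p\cup J$. Multiplication by $f$ identifies $\E^\alpha_\mu$ with $\E^\alpha_{\mu+\omega}$, and preserves horizontal parts and leading roots.

Write $X_f\cong Q^u\times Z$ as in (F4), where $M$ has simple roots $S^p\cup J$. The algebra $\CC[Z]=\CC[X_f]^{Q^u}$ is the direct sum of the modules $V_M(\lambda)$ generated by those $f_\lambda$ that are regular on $X_f$. So $Z$ is a spherical $M$-variety with the same $\Xi$ and $S^p$. A $(B\cap M)$-semiinvariant field on $Z$ defines a $B$-semiinvariant field on $Q^u\times Z$, with the same horizontal part and the same leading root.

Suppose that $C_\alpha=J=\{\alpha\}$ and that $\alpha$ has type $(a)$ or $(b)$. Then $(M,M)$ acts on $Z$ through a group of type $\mathsf A_1$, and $\dim Z=\rk\Xi+1$. The invariants form a ring $O$ of Laurent polynomials in $\rk\Xi-|\Div(\alpha)|$ variables. Each $s_E$ with $E\in\Div(\alpha)$ generates a two-dimensional module, and these modules generate $\CC[Z]$ over $O$.

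\begin{lemma}\label{lemma:vertical}
Let $\mu$ be dominant. Suppose that $\beta\in\Psi(\mu)$ is blocked neither by an element of $J$ nor by a toric divisor in $\Div(\alpha)$. Then $\beta$ is the leading root of an element of $\E^\alpha_\mu$.
\end{lemma}
\begin{proof}
Put $\chi=\mu-\beta$. Adding a multiple of $\omega$ to $\mu$, we may assume that $f_\chi$ has no pole outside $\Div(\alpha)$, and that $\chi_\gamma\ge3$ for $\gamma\notin S^p\cup J$. For $\gamma\in S$, let $\beta-p_\gamma\gamma,\dots,\beta+q_\gamma\gamma$ be the $\gamma$-string through $\beta$ in $\Phi\cup\{0\}$. Then
\begin{equation}\label{eq:string}
\chi_\gamma-q_\gamma=\mu_\gamma-p_\gamma .
\end{equation}
If $p_\gamma\le\mu_\gamma$ for all $\gamma\in J$, then $\chi_\gamma\ge q_\gamma\geq 0$ for all $\gamma\in S$. By (F1) and the hypothesis $f_\chi$ is regular, and Lemma~\ref{lemma:PRV} applies.

So we may assume $p_\alpha\ge m=\mu_\alpha+1$. Since $\alpha$ does not block $\beta$, the weight $\delta=\beta-m\alpha$ is a root outside $\Phi^u$. Either $\delta=-\alpha$, or $\delta$ is a positive root of $L$.

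In the first case $\beta=\alpha$, $C_\alpha=\{\alpha\}$ and $\chi_\alpha=-1$. Type $(a)$ is excluded by the hypothesis, and type $(2a)$ by parity. A partner $\alpha'$ is excluded because it would have $\mu_{\alpha'}=-1$. So $\Div(\alpha)=\{E\}$, and the above generators of $\CC[Z]$ show that $e_\alpha\CC[Z]\subseteq s_E\CC[Z]$. The field $f_\chi e_\alpha$ on $Z$ is therefore regular, as required.

In the second case $C_\alpha\ne\{\alpha\}$, so $J=\{\alpha\}$, and $\supp\beta\subseteq C_\alpha$. Take any semiinvariant rational field $\xi$ on $Z$ with weight $\mu$ and leading root $\beta$. By Lemma~\ref{lemma:Delta} it is enough to show that $\Delta_\alpha\xi=0$. Otherwise this field on $Z$, which has weight $\chi+\delta$, has a leading root $\delta'$. It is zero or an element of $\Phi^u$ supported in $C_\alpha$, and $\eta=\delta'-\delta$ lies in $\Xi$.

Thus $\eta$ is orthogonal to $S^p$, so $\pair{\delta^\vee}{\delta'}=2$ with $\delta'\ne\delta$. It follows that $C_\alpha$ is doubly laced, that $\delta$ is short, and that $\eta$ is a short positive root. Being orthogonal to $C_\alpha\smallsetminus\{\alpha\}$, the root $\eta$ is the highest short root of $C_\alpha$, and $\eta_\alpha>0$. The root $\beta$ is also dominant for $C_\alpha$, because $p_\alpha\ge1$ and $p_\alpha+q_\alpha\le2$. It is not $\eta$, since $\eta+\delta$ is a root while $e_\beta$ is fixed by $U\cap L$. So $\beta$ is long. As $\beta-m\alpha$ is short, $\alpha$ is short and $m=1$. Then
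\[
\pair{\eta^\vee}{\beta}=\pair{\eta^\vee}{\alpha}=1.
\]
But $\pair{\eta^\vee}{\beta}$ is even, because $\beta$ is long and $\eta$ is short: contradiction.
\end{proof}

\begin{lemma}\label{lemma:horizontal}
If $\mu\in\R$ has toric divisor $E$, then some element of $\E^\alpha_\mu$ has horizontal part $\rho(E)$.
\end{lemma}
\begin{proof}
Suppose first that $\Div(\alpha)=\{E,E'\}$. Put $x_1=s_E$, $y_1=s_{E'}$, $x_2=e_{-\alpha}x_1$ and $y_2=e_{-\alpha}y_1$. These functions generate $\CC[Z]$ over $O$, and $x_1y_2-x_2y_1\in O$. This relation is irreducible, so for dimension reasons it is the only one. Hence $y_1\partial/\partial x_1+y_2\partial/\partial x_2$ is an $(M,M)$-invariant derivation of $\CC[Z]$. We multiply it by $f_\mu x_1/y_1$, which has order $0$ along $E$ and order $\mu_\alpha\ge0$ along $E'$.

Suppose now that $E\notin\Div(\alpha)$ and $\mu_\alpha>0$. For large $n$, the weight $\chi=\mu+n\omega$ has $f_\chi$ regular and $\chi_\gamma>0$ for all $\gamma\notin S^p$. Choose $x\in\Lie T$ that restricts to $\rho(E)$ on $\Xi$ and vanishes on $S^p$. Apply Lemma~\ref{lemma:PRV} and divide by $f^n$.

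Finally, suppose that $E\notin\Div(\alpha)$ and $\mu_\alpha=0$. A spherical root $\sigma$ supported in $S^p\cup J$ is orthogonal to $\mu$. So $\pair{\rho(E)}\sigma=0$, by (F2) and condition (\ref{def:root:3}) of Definition~\ref{def:root}. If $V_M(\kappa)\subseteq V_M(\lambda)V_M(\nu)$ in $\CC[Z]$, then $\lambda+\nu-\kappa$ is a combination of such spherical roots: this follows from (F3) after multiplying by powers of $f$. Therefore the operator that acts on $V_M(\lambda)$ by the scalar $\pair{\rho(E)}\lambda$ is a derivation of $\CC[Z]$. We multiply it by $f_\mu$.
\end{proof}

\section{Gluing}\label{s:gluing}

We come to the main step. Hypothesis $(*)$ below will be arranged afterwards, by adding divisors to $X$.

\begin{proposition}\label{prop:glue}
Let $X$ be affine and factorial, and let $\mu$ be dominant. Let $\beta_0\in\Psi^+(\mu)$, or let $\beta_0=0$ and $\mu\in\R$ with toric divisor $E_0$. Assume:
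\begin{itemize}
\item[$(*)$] if $\beta\in\Psi(\mu)$ is not blocked by any $G$-stable divisor, then $\beta-\beta_0\in\QQ_{\ge0}\Sigma$.
\end{itemize}
Then $\E_\mu$ contains a regular field with leading root $\beta_0$, and with horizontal part $\rho(E_0)$ if $\beta_0=0$.
\end{proposition}
\begin{proof}
Let $I$ be the disjoint union of $S\smallsetminus S^p$ and the set of toric divisors. The regular fields in $\E_\mu$ form the space $\bigcap_{i\in I}\E^i_\mu$. By Lemmas~\ref{lemma:toric}, \ref{lemma:vertical} and~\ref{lemma:horizontal} there are fields $\xi_i\in\E^i_\mu$ with the required leading term. After scaling, all non-zero differences $\xi_i-\xi_j$ are vertical with leading root $>\beta_0$.

If the $\xi_i$ are not all equal, let $\beta$ be the least of these leading roots. We will modify the $\xi_i$, keeping their leading terms, so that $\beta$ increases. Since $\Psi(\mu)$ is finite, this proves the proposition. Choose constants $c_i$ such that
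\[
\xi_i-\xi_j=(c_i-c_j)f_{\mu-\beta}\,e_\beta+(\text{terms with roots}>\beta).
\]
If $j$ blocks $\beta$, then no element of $\E^j_\mu$ has leading root $\beta$, by Lemmas~\ref{lemma:toric} and~\ref{lemma:Delta}. Hence
\begin{equation}\label{eq:nested}
c_i=c_j\quad\text{if $j$ blocks $\beta$ and $\E^i_\mu\subseteq\E^j_\mu$.}
\end{equation}

We claim that $c_i$ has the same value $c$ for all $i$ that block $\beta$. Grant this, taking $c=0$ if nothing blocks $\beta$, and consider $i$ with $c_i\ne c$. Then $i$ does not block $\beta$. If $i$ is a simple root, then by (\ref{eq:nested}) neither do its partners nor the toric divisors it moves. So $\E^i_\mu$ contains a field with leading root $\beta$, by Lemma~\ref{lemma:toric} or Lemma~\ref{lemma:vertical}. Subtracting a multiple of it from $\xi_i$ we obtain $c_i=c$, which is the desired modification.

We prove the claim by examining the pairs of elements of $I$ that block $\beta$.

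{\em Two toric divisors $E,E'$.} If $\{E,E'\}=\Div(\alpha)$ for some $\alpha$, then $c_E=c_\alpha=c_{E'}$ by (\ref{eq:nested}). Otherwise $c_E=c_{E'}$ by Lemma~\ref{lemma:toric}(1).

{\em A toric divisor $E$ and a simple root $\alpha$.} Put $m=\mu_\alpha+1$ and suppose $c_E\ne c_\alpha$. By Lemma~\ref{lemma:Delta}, the field
\[
\Delta_\alpha(\xi_E-\xi_\alpha)=\Delta_\alpha\xi_E
\]
is regular along $E$ and has leading root $\beta-m\alpha$. Its degree is $\mu-\beta$, which is negative on $\rho(E)$. If $\beta\ne m\alpha$ this contradicts Lemma~\ref{lemma:toric}(1). If $\beta=m\alpha$, choose $F\in\Div(\alpha)$ different from $E$. The field maps $s_F$ to a non-zero multiple of $f_{\mu-\beta}s_F$, which has a pole along $E$, again a contradiction.

These two cases prove the claim if some toric divisor blocks $\beta$. We assume from now on that none does.

{\em Two simple roots $\alpha\ne\alpha'$.} Put $m=\mu_\alpha+1$ and $m'=\mu_{\alpha'}+1$. Both roots are in $\supp\beta$, so Lemma~\ref{lemma:two} applies. In case (1) of that lemma, up to exchanging the two roots, $\alpha'$ blocks the element $\beta-m\alpha$ of $\Psi(\mu-m\alpha)$. If $c_\alpha\ne c_{\alpha'}$, this element is the leading root of
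\[
\Delta_\alpha(\xi_{\alpha'}-\xi_\alpha)=\Delta_\alpha\xi_{\alpha'}\in\E^{\alpha'}_{\mu-m\alpha},
\]
which contradicts Lemma~\ref{lemma:Delta}.

It remains to exclude case (2) of Lemma~\ref{lemma:two}. There $\mu_\alpha=\mu_{\alpha'}=0$, and $\mu_\gamma=\beta_\gamma=0$ for the other $\gamma\in\supp\beta$. By $(*)$ we have $\beta-\beta_0\in\QQ_{\ge0}\Sigma$. If $\beta_0\ne0$, this gives $\supp\beta_0\subseteq\supp\beta$, contradicting Lemma~\ref{lemma:support}. If $\beta_0=0$, then $\beta$ is a non-negative combination of spherical roots orthogonal to $\mu$. Condition (\ref{def:root:3}) of Definition~\ref{def:root} gives $\pair{\rho(E_0)}{\mu-\beta}\le-1$. So $E_0$ blocks $\beta$, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:precise} and~\ref{thm:main}]
Let $X$ be any spherical variety. By Lemma~\ref{lemma:cox} and Proposition~\ref{prop:necessary}, only the stated horizontal parts and leading roots can occur. We show that they do occur. We may remove from $X$ the $G$-orbits of codimension $\ge2$.

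Let $\beta_0\in\Psi^+(\mu)$, or let $\beta_0=0$ and $\mu\in\R$ with toric divisor. Choose integral generators $v_1,\dots,v_k$ of the cone $\V$. The $(G\times\Gm^k)$-variety $X\times\Gm^k$ has lattice $\Xi\oplus\ZZ^k$ and valuation cone $\V\times\QQ^k$. By the theory of embeddings \cite{Kn91}, we can add to it invariant divisors $D_1,\dots,D_k$ with $\rho(D_j)=(v_j,b_j)$, where $b_j$ is the $j$-th coordinate of $\ZZ^k$. Call the result $X'$. Extend $\mu$ to a weight $\mu'$ so that $\pair{\rho(D_j)}{\mu'-\beta_0}=0$ for all $j$.

The pair $(\mu',\beta_0)$ satisfies on $X'$ the same assumption as $(\mu,\beta_0)$ on $X$. If no $D_j$ blocks $\beta\in\Psi(\mu')$, then $\pair{v_j}{\beta-\beta_0}\le0$ for all $j$, so $(*)$ holds. Lemma~\ref{lemma:cox} and Proposition~\ref{prop:glue} provide a regular field on $X'$ with the required leading term. Its component tangent to $X$ along $X\times\{1\}$ is the field we need.

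Finally, let $f_\mu$ be regular. Since $\Sigma$ is linearly independent, $N(\mu)$ is spanned by the integral points $v$ of $\V\cap N(\mu)$. Add to $X\times\Gm$ an invariant divisor $D$ with $\rho(D)=(v,1)$. Then $(\mu,-1-\pair v\mu)$ is a Demazure root with divisor $D$. The corresponding field has horizontal part $(v,1)$, and it induces on $X$ a regular field with horizontal part $v$.
\end{proof}

On an affine variety, $B$-root subgroups correspond to non-zero locally nilpotent $B$-semiinvariant derivations, up to scalars.

\begin{corollary}\label{cor:affine}
Let $X$ be affine. A regular $\xi\in\E_\mu$ is locally nilpotent if and only if it is vertical or $\mu\in\R$. Hence the weights of the $B$-root subgroups of $X$ are the Demazure roots with toric divisor, together with the dominant weights $\mu$ such that $\Psi^+(\mu)\ne\varnothing$.
\end{corollary}
\begin{proof}
If $\xi$ is not vertical and $\mu\notin\R$, then $f_\mu$ is regular. Some regular $f_\nu$ then divides $\xi(f_\nu)\ne0$, so $\xi$ is not locally nilpotent.

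For the converse we may assume that $X$ is factorial, by Lemma~\ref{lemma:cox}. Let $P^u\times Z$ be the open $B$-orbit if $\xi$ is vertical. Otherwise let it be the chart of Lemma~\ref{lemma:toric} for the divisor of $\mu$. By (\ref{eq:form}), $\xi$ preserves $\CC[Z]$ and is locally nilpotent there. Grade $\CC[P^u]$ by height. Then $\xi$ maps each homogeneous element of $\CC[P^u]$ to a $\CC[Z]$-combination of elements of lower degree. So $\xi$ is locally nilpotent.
\end{proof}

\section{The automorphism group of a complete spherical variety}\label{s:aut}

Let $D$ be a union of $G$-stable prime divisors, the main case being $D=\varnothing$. Let $\Vect(X,D)$ be the module of vector fields tangent to $D$. Let $\R_D$ be the set of Demazure roots whose divisor is not contained in $D$.

\begin{theorem}\label{thm:complete}
Suppose that $\CC[X]=\CC$, for example that $X$ is complete. Then, as a $G$-module,
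\[
\Vect(X,D)\cong\Vect(G/P_-)\oplus\Sigma^\perp\oplus\bigoplus_{\lambda\in\R_D}V(\overline\lambda).
\]
The first two summands account for the leading terms of degree $0$, and $V(\overline\lambda)$ for the unique one of degree $\lambda$.
\end{theorem}
\begin{proof}
Let $D=\varnothing$. Each $f_\chi$ with $\chi\ne0$ has a pole. So the spaces $N(\mu)$ contribute $N(0)=\Sigma^\perp$, and one module for each Demazure root with toric divisor.

Consider $\beta\in\Psi^+(\mu)$, of degree $\chi=\mu-\beta$. For $\chi=0$ the conditions on $\beta$ depend only on $S^p$. These terms give $\Vect(G/P_-)$, by Theorem~\ref{thm:main} applied to $G/P_-$.

If $\chi\ne0$, let $E$ be a pole of $f_\chi$. It is not toric, so it is moved by some $\alpha$ with $\chi_\alpha<0$. By (\ref{eq:string}) we have $p_\alpha\ge m=\mu_\alpha+1$, so $\beta-m\alpha$ is $-\alpha$ or a positive root of $L$. In the first case $\chi_\alpha=-1$, $E$ is linear and $\beta=\theta_E$, as in the proof of Lemma~\ref{lemma:vertical}. In the second case $p_\alpha=m$, so (\ref{eq:string}) gives $q_\alpha=0$ and $\chi_\alpha=-1$. Then $\beta$ is the highest root of $C_\alpha$, and the coefficient of $\alpha$ in $\beta$ equals $\pair{\alpha^\vee}\beta$. By the list of highest roots, this happens only at the ends of $\mathsf A_n$ and at the short end of $\mathsf C_n$. Again $E$ is linear and $\beta=\theta_E$. Since $\alpha$ is the only element of $\supp\beta\smallsetminus S^p$, the pole $E$ is unique. Thus $\chi\in\R$ and $\mu=\overline\chi$.

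Conversely, let $\lambda\in\R$ have a linear divisor $E\in\Div(\alpha)$. Then $\theta_E-(\overline\lambda_\alpha+1)\alpha=s_\alpha\theta_E$ is not in $\Phi^u\cup\{0\}$, and nothing other than $\alpha$ can block $\theta_E$. So $\theta_E\in\Psi^+(\overline\lambda)$.

By Lemma~\ref{lemma:tangent}, a regular semiinvariant field fails to be tangent to a $G$-stable divisor $E$ exactly when its degree is a Demazure root with divisor $E$. This gives the statement for any $D$.
\end{proof}

For the rest of this section and in the next, $X$ is complete, and $A$ is the identity component of the stabilizer of $D$ in $\Aut(X)$. Thus $\Lie A=\Vect(X,D)$. To locate the unipotent radical we need two lemmas.

\begin{lemma}\label{lemma:dominant}
We have $(\lambda,\sigma)\ge0$ for all $\lambda\in\R$ and $\sigma\in\Sigma$.
\end{lemma}
\begin{proof}
We may assume that $\lambda$ has a linear divisor $E\in\Div(\alpha)$. Since $\lambda_\gamma\ge0$ for $\gamma\ne\alpha$, we may also assume $\alpha\in\supp\sigma$. We use the list of spherical roots with their compatible sets $S^p$ \cite{Lu01,Ti11}. In that list, if $\supp\sigma\smallsetminus S^p$ is a single root, then its colors are not linear. If it has more elements, then $\sigma$ is proportional to a positive root or to a sum of partners. So here $\sigma$ is proportional to a positive root not supported in $C_\alpha$, and the reflection $s$ in $\theta_E$ keeps it positive. Since $\pair{\theta_E^\vee}\lambda=-1$, we have $s\lambda=\overline\lambda$, and $(\lambda,\sigma)=(\overline\lambda,s\sigma)\ge0$.
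\end{proof}

\begin{lemma}\label{lemma:valuation}
Let $v\in\V$, and let $\xi\in\E_\mu$ have degree $\chi$. If $v(\xi h)\ge v(h)+c$ for all $h\in\CC(X)$, then $\pair v\chi\ge c$. In particular, if $v$ is $A$-invariant then it is non-negative on $\R_D$.
\end{lemma}
\begin{proof}
If $\xi$ is not vertical, take $h=f_\nu$ with $\xi f_\nu\ne0$. Otherwise let $\beta$ be its leading root. On the variety $Y$ of Lemma~\ref{lemma:cox} put $s=\prod_Es_E$ and $h=(e_{-\beta}s)/s$. Then $h\in\CC(X)$, and $v(h)\ge0$ because $v$ lifts to an invariant valuation of $\CC(Y)$. Moreover $e_\beta h$ is a non-zero constant, and $e_{\beta'}h=0$ for $\beta'>\beta$. By (\ref{eq:lead}), $\xi h$ is a non-zero multiple of $f_\chi$.

An $A$-invariant valuation lifts to an invariant valuation of $\CC(A)$ by \cite[Lemma~7.4]{Pe17}. The filtration it defines on $\CC[A]$ is stable under $A$, hence under $\Lie A$. So the hypothesis holds with $c=0$ for all $\xi\in\Lie A$.
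\end{proof}

\begin{definition}
An element $\lambda\in\R_D$ is {\em semisimple} if $\lambda+\lambda'\in\QQ\Sigma$ for some $\lambda'\in\R_D$, and {\em unipotent} otherwise.
\end{definition}

\begin{theorem}\label{thm:levi}
The $G$-module $\Lie A^u$ is the direct sum of the $V(\overline\lambda)$ with $\lambda\in\R_D$ unipotent. The following are equivalent:
\begin{enumerate}
\item $A$ is reductive;
\item all elements of $\R_D$ are semisimple;
\item $\sum_{\lambda\in\R_D}\dim V(\overline\lambda)\cdot\lambda\in\QQ\Sigma$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $K$ be the connected centralizer of $G$ in $A$. It is a torus, because the equivariant automorphism group of a spherical homogeneous space is diagonalizable. By Theorem~\ref{thm:precise} and Lemma~\ref{lemma:support}, $\Lie K$ consists of one field $\zeta_z$ for each horizontal part $z\in\Sigma^\perp$. Since $\zeta_z$ commutes with $\fg$, the operator $\ad\zeta_z$ multiplies a leading term of degree $\chi$ by $\pair z\chi$. So the isomorphism of Theorem~\ref{thm:complete} can be chosen with $\ad\zeta_z$ equal to $\pair z\lambda$ on $V(\overline\lambda)$, and to zero on the first two summands.

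Put $\fn=\Lie A^u$, with lower central series $\fn=\fn^1\supseteq\fn^2\supseteq\cdots$. Choose exponential coordinates on $A^u$ adapted to it, and give weight $i$ to those corresponding to $\fn^i/\fn^{i+1}$. The resulting degree on $\CC[A^u]$ is preserved by automorphisms of $A^u$. It is strictly lowered by invariant vector fields, by the Campbell--Hausdorff formula. For $h\in\CC(X)$, let $-v(h)$ be the degree in $u$ of the rational function $(u,x)\mapsto h(ux)$ on $A^u\times X$. Then $v$ is an $A$-invariant valuation, and $v(\xi h)\ge v(h)+1$ for $\xi\in\fn$. By Lemma~\ref{lemma:valuation}, $v$ is non-negative on $\R_D$, and positive on the degrees of the $B$-eigenvectors of $\fn$.

Identify $N$ with $\QQ\Xi$ by the scalar product, and let $z$ be the orthogonal projection of $v$ on $\Sigma^\perp$. Then $z-v\in\QQ\Sigma$ has non-negative scalar products with $\Sigma$, so $z-v\in\QQ_{\ge0}\Sigma$ by (F3). Lemma~\ref{lemma:dominant} gives $\pair z\lambda\ge\pair v\lambda$ for all $\lambda\in\R_D$. Hence the eigenvalues of $\ad\zeta_z$ are non-negative on $\Lie A$ and positive on $\fn$.

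Let $A'$ be a Levi subgroup of $A$ containing $K$ and the image of $G$. On $\Lie A'$ the operator $\ad\zeta_z$ has trace zero, so it vanishes there. Therefore $\fn$ is the sum of the $V(\overline\lambda)$ with $\pair z\lambda>0$, and such $\lambda$ are clearly unipotent. If $\pair z\lambda=0$, then $\lambda|_{\Sigma^\perp}$ is a weight of $K$ on $\Lie A'$, and so is its opposite. The latter is zero, or the restriction of an element of $\R_D$. In both cases $\lambda$ is semisimple.

This proves the first assertion and the equivalence of (1) and (2). The sum in (3) restricts on $\Sigma^\perp$ to the trace of $\Lie K$ on $\Lie A$. This trace vanishes if $A$ is reductive, and it is positive on $\zeta_z$ otherwise.
\end{proof}

For toric varieties, the equivalence of (1) and (2) goes back to Demazure; criteria of the kind (3) are found in \cite{Ni06}.

\begin{corollary}
If $H\subseteq G$ is spherical and $N_G(H)/H$ is finite, then $\Aut^\circ(X)$ is semisimple for every complete embedding $X$ of $G/H$.
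\end{corollary}
\begin{proof}
Here $K$ is trivial, so $\QQ\Sigma=\QQ\Xi$ and $\Aut^\circ(X)$ is reductive. Its connected center is contained in $K$.
\end{proof}

\section{Orbits and transitive actions}\label{s:orbits}

For a $G$-orbit $\mathcal O\subseteq X$, let $\mathcal C_{\mathcal O}$ be the cone generated by the $\rho(E)$ with $E\supseteq\mathcal O$. Recall from \cite{Kn91} that $v\in\V$ has center $\overline{\mathcal O}$ if and only if it lies in the relative interior $\mathcal C_{\mathcal O}^\circ$.

\begin{theorem}\label{thm:orbits}
The $A$-invariant valuations of $\CC(X)$ form the cone
\[
\V_D=\{v\in\V\mid\pair v\lambda\ge0\text{ for all }\lambda\in\R_D\}.
\]
The closures of the $A$-orbits are the varieties $\overline{\mathcal O}$ such that $\mathcal C^\circ_{\mathcal O}$ meets $\V_D$. In particular, $X$ is homogeneous under $\Aut^\circ(X)$ if and only if $\R\cup(-\Sigma)$ generates $\QQ\Xi$ as a convex cone.
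\end{theorem}
\begin{proof}
One inclusion is Lemma~\ref{lemma:valuation}. Conversely, let $v\in\V_D$ be non-zero and primitive. Let $X'$ be the union of the $G$-orbits of $X$ of codimension $\le1$, together with a $G$-stable divisor $F$ with $\rho(F)=v$ if there is not one already. For $X'$ and $D\cup F$, the set of Demazure roots in Theorem~\ref{thm:complete} is exactly $\R_D$. So the inclusion $\Vect(X',D\cup F)\subseteq\Lie A$ is an equality. The local flows of $\Lie A$ therefore preserve $F$ near a general point. Hence an analytic neighborhood of the identity in $A$ fixes $v$, and so does $A$.

An irreducible closed subset is $A$-stable if and only if it is the center of an $A$-invariant valuation, as one sees by taking its normalized blow-up. Such a subset has a dense $G$-orbit, so it is the closure of an $A$-orbit. Finally, $\Aut^\circ(X)$ is transitive if and only if $\V_\varnothing=\{0\}$, and $\V_\varnothing$ is the dual cone of $\R\cup(-\Sigma)$.
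\end{proof}

When $G$ maps onto a Levi subgroup of $A$, the cone $\V_D$ is the one attached to the open $A$-orbit in \cite[Definition~6.12]{Pe17}. This follows from \cite{Pe26}, where the relation of that cone with orbits is also established.

Following Brion \cite{Br07b}, a smooth complete variety with a normal crossing divisor $D$ is {\em log homogeneous} if $T_X(-\log D)$ is globally generated. By loc.\ cit., if its Albanese variety is trivial then it is spherical under a Levi subgroup of $A$, and $D$ has simple normal crossings. The next result tells which spherical varieties arise in this way.

\begin{corollary}\label{cor:log}
Let $X$ be smooth and complete, and let $D$ have simple normal crossings. Then $(X,D)$ is log homogeneous if and only if every $G$-orbit $\mathcal O$ with $\mathcal C^\circ_{\mathcal O}\cap\V_D\ne\varnothing$ is open in a stratum of $(X,D)$.
\end{corollary}
\begin{proof}
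By Theorem~\ref{thm:orbits}, the condition says that the strata are the $A$-orbits. This is clearly necessary. Conversely, the normal bundle of a stratum is spherical under $G$ by \cite{Pa99}. So the stabilizer in $A$ of a point $x$ of the stratum has a dense orbit in the normal space, and its Lie algebra maps onto the diagonal endomorphisms of that space. These form the kernel of the map from the fiber of $T_X(-\log D)$ at $x$ onto the tangent space of the stratum. Hence $\Lie A$ spans this fiber.
\end{proof}

\section{Examples}\label{s:examples}

\begin{example}
Let $X$ be the projective space of symmetric $n\times n$ matrices, with $G=\SL(n)$ and $n\ge3$. The elements of $\Div$ are the zero sets of the leading minors $d_1,\dots,d_n$. The colors have type $(2a)$, and $E=\{d_n=0\}$ is $G$-stable. The weight of $d_1^n/d_n$ satisfies the first two conditions of Definition~\ref{def:root}. It fails the third, because it is orthogonal to $2\alpha_{n-1}$, on which $\rho(E)$ is negative. The only Demazure root is the weight of $d_1d_{n-1}/d_n$, and we recover
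\[
\mathfrak{sl}(S^2\CC^n)\cong\mathfrak{sl}_n\oplus V(2\omega_1+2\omega_{n-1}).
\]
\end{example}

\begin{example}
Let $X=\PP(\CC^2\oplus\CC^2)$ and $G=\GL(2)$, with $B$-semiinvariant coordinates $x,y$ on the two summands and determinant $d$. The simple root has type $(a)$. The Demazure roots are the weights of $x/y$, $y/x$, $x^2/d$, $xy/d$ and $y^2/d$, and the divisors of the first two are colors. Theorem~\ref{thm:complete} gives the dimension $3+1+(1+1+3+3+3)=15$.
\end{example}

\begin{example}
Let $n\ge3$, let $a\ge b$ be coprime positive integers, and let $X$ be the hypersurface
\[
x_1y_1+\dots+x_ny_n=s^{a+b}
\]
in the weighted projective space where $x_i,y_i,s$ have degrees $a,b,1$. The group $G=\GL(n)$ acts on $x$ and $y$ by dual representations. Let $(i,j)\in\Xi=\ZZ^2$ be the weight of $x_1^iy_n^js^{-ai-bj}$. Then $\Sigma=\{(1,1)\}$, and both colors are linear.

For $a=b=1$ the Demazure roots are $(1,0)$, $(0,1)$ and $\pm(1,-1)$. They are all semisimple, and we find the Lie algebra $\mathfrak{so}_{2n+1}$ of the quadric. For $a>b\ge2$ they are the pairs $(-1,j)$ with $1\le j\le a/b$, and they are all unipotent. In this case $\Aut^\circ(X)$ is not reductive, although it preserves the open $G$-orbit.
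\end{example}

\begin{example}
Let $X$ be the smooth non-homogeneous projective horospherical $\mathsf G_2$-variety of Picard number one. It has $\Xi=\ZZ(\omega_2-\omega_1)$, two linear colors and no $G$-stable divisor. The only Demazure root is $\lambda=\omega_2-\omega_1$, with $\overline\lambda=\lambda+\alpha_1=\omega_1$. Thus $\Aut^\circ(X)$ has Levi subalgebra $\fg\oplus\CC$ and a unipotent radical of dimension $7$, in agreement with \cite{Pa09}.
\end{example}

\end{document}
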